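\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\V}{\mathbb V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bF}{\bar F}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

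\title{Spectral stability implies nonlinear stability for Boltzmann shocks of arbitrary amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a spectrally stable shock profile of the hard-sphere Boltzmann equation, of any Mach number, is nonlinearly asymptotically stable, both under planar perturbations and under localized perturbations in $\R^3$. No zero-mass condition is imposed. In the planar case we obtain heat-kernel decay rates in every $L^p$ and convergence to the translate selected by the conservation laws; conversely, an unstable eigenvalue implies nonlinear orbital instability. This reduces the one- and three-dimensional stability of strong Boltzmann shocks to an eigenvalue problem on a compact set of frequencies, as envisaged in the program of Pogan and Zumbrun.
\end{abstract}

\maketitle

\section{Introduction}

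We study the long-time behavior, near a planar shock of arbitrary strength, of solutions of the hard-sphere Boltzmann equation
\be\label{B}
F_t+\xi_1F_x+\tilde\xi\cdot\nabla_yF=Q(F,F),\qquad (x,y)\in\R\times\R^{d-1},\quad \xi=(\xi_1,\tilde\xi)\in\R^3 .
\ee
Either $d=3$, or $d=1$, in which case $y$ and its dual variable $\eta$ are to be omitted. Here $Q(f,g)=Q^+(f,g)-\frac12(f\nu_g+g\nu_f)$, with
$$
Q^+(f,g)=\iint|\xi-\xi_*|f(\xi')g(\xi_*')\,d\Omega\,d\xi_*,\qquad \nu_f=\int|\xi-\xi_*|f(\xi_*)\,d\xi_*,
$$
where $\xi',\xi_*'=\frac12(\xi+\xi_*\pm|\xi-\xi_*|\Omega)$ and $d\Omega$ is normalized measure on the sphere. The conserved quantities and their fluxes are $Uf=\int(1,\xi,|\xi|^2/2)f\,d\xi$ and $Jf=U(\xi_1f)$. Recall that $UQ=0$.

Let $M_\pm$ be Maxwellians with density $\varrho_\pm$, velocity $(v_\pm,0,0)$, temperature $T_\pm$, pressure $p_\pm=\varrho_\pm T_\pm$ and sound speed $c_\pm=(5T_\pm/3)^{1/2}$, forming a standing Euler shock:
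$$
JM_+=JM_-,\qquad v_->c_-,\qquad 0<v_+<c_+ .
$$
The Mach number $v_-/c_-$ may be any number in $(1,\infty)$, and $T_+>T_-$. Fix any $b\in(0,1/(2T_+))$, as small as one likes, and let $\V\subset\bH\subset\V'$ be the $L^2$ spaces of the measures $\br\xi^je^{b|\xi|^2}d\xi$, $j=1,0,-1$. A \emph{shock profile} is a nonnegative $\bF\in C(\R;\V)$ such that $\xi_1\bF'=Q(\bF,\bF)$ in distributions and $\bF(x)\to M_\pm$ in $\V$ as $x\to\pm\infty$.

Put $L(x)=2Q(\bF(x),\cdot)$ and $\cL_\eta=-\xi_1\partial_x-i\eta\cdot\tilde\xi+L(x)$. Let $\cZ$ be the set of $(\lambda,\eta)$ with $\Re\lambda\ge0$ and $\eta\in\R^{d-1}$. We call $\bF$ \emph{spectrally stable} if the following hold.

\smallskip
(D1) For $(\lambda,\eta)\in\cZ\setminus\{0\}$, the equation $\cL_\eta f=\lambda f$ has no nonzero solution in $L^2(\R;\V)$.

(D2) The only solutions of $\cL_0f=0$ in $L^2(\R;\V)$ are the multiples of $\bF'$.
\smallskip

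\begin{remark}
For $d=1$, failure of either condition gives a solution $e^{\lambda t}f$ of the linearized equation that does not approach the span of $\bF'$. Thus (D1)--(D2) are necessary for linearized orbital asymptotic stability. We assume nothing about essential spectrum, resolvent bounds, monotonicity, or the rate at which $\bF$ converges.
\end{remark}

Let $I_m=m+[0,1]^d$ for $m\in\mathbb Z^d$, and $\cY_T=C([0,T];H^2(\R^d;\bH))\cap L^2(0,T;H^2(\R^d;\V))$. We measure the initial perturbation by
$$
E_0=\sum_m\|F_0-\bF\|_{H^2(I_m;\bH)}\lesssim\|\br{(x,y)}^2(F_0-\bF)\|_{H^2(\R^d;\bH)} .
$$
Stability then takes the following form.

\begin{theorem}\label{main}
Let $\bF$ be a spectrally stable shock profile of any Mach number. If $F_0\ge0$ and $E_0$ is sufficiently small, then \eqref{B} has a unique global solution with $F(0)=F_0$ and $F-\bF\in\cY_T$ for all $T$. It is nonnegative, and the following hold with $C$ independent of $F_0$.

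{\rm(i)} If $d=1$, there is a shift $\delta(t)$ such that, for $1\le p\le\infty$,
$$
\|F(t)-\bF(\cdot-\delta(t))\|_{L^p(\R;\bH)}\le CE_0\br t^{-\frac12(1-\frac1p)},\qquad
|\delta(t)|+\br t^{1/2}|\dot\delta(t)|\le CE_0 .
$$
Moreover $\delta(t)\to\delta_\infty$, the unique number for which $\int U(F_0-\bF(\cdot-\delta_\infty))\,dx$ lies in the span of the four outgoing Euler eigenvectors at $M_+$.

{\rm(ii)} If $d=3$, then $\|F(t)-\bF\|_{L^\infty(\R^3;\bH)}$ is at most $CE_0$ and tends to $0$ as $t\to\infty$. Moreover there is a front $\delta(t,y)$ such that
$$
\|F-\bF(x-\delta)\|_{L^4(\R_+\times\R^3;\bH)}+\|\delta\|_{L^6(\R_+\times\R^2)}+\|\nabla_{t,y}\delta\|_{L^2(\R_+\times\R^2)}\le CE_0 .
$$
\end{theorem}

The second theorem locates the possible violations of (D1) and gives a converse.

\begin{theorem}\label{conv}
Let $\bF$ be any shock profile.

{\rm(i)} The points at which {\rm(D1)} fails form a bounded set. If {\rm(D2)} holds, they form a compact subset of $\cZ\setminus\{0\}$, which is finite if $d=1$.

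{\rm(ii)} Let $d=1$, and suppose that {\rm(D1)} fails at a point with $\Re\lambda>0$. Then there are $\theta>0$ and data $F_0\ge0$ with $E_0$ arbitrarily small whose solutions satisfy $\inf_s\|F(t)-\bF(\cdot-s)\|_{L^\infty(\R;\bH)}\ge\theta$ at some time.
\end{theorem}

\begin{remark}
These are theorems about a given profile. We do not construct profiles, and we do not verify (D1)--(D2) for any particular one. Theorem \ref{main} is conditional in the same sense as the large-amplitude theorems for finite-dimensional systems in \cite{ZH,MaZ2,GMWZ}.
\end{remark}

Weak profiles were constructed in \cite{CN,MZ}. Liu and Yu \cite{LY} proved their positivity and their stability under zero-mass perturbations, and Yu \cite{Yu} removed the zero-mass condition. Three-dimensional perturbations and composite waves are treated in \cite{DX,WY}. All of these results require small amplitude, and we know of no earlier stability theorem, conditional or not, for strong Boltzmann shocks. That problem was raised in \cite{MaZ1}. A spectral approach to it, in one and several dimensions, is the stated long-term goal of \cite{PZ,Z}, whose results on the tails of profiles were completed by Nazarov and Zumbrun \cite{NZ}.

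Two things obstruct the finite-dimensional theory. First, multiplication by $\xi_1$ has $0$ in its essential spectrum, so the resolvent equation is not a well-posed ODE and its kernel is not integrable \cite{PZ}. Second, a strong shock has no common symmetrizing norm; if $T_+\ge2T_-$, then $M_+$ does not even belong to $L^2(M_-^{-1}d\xi)$. We use no Evans function and no symmetry in the interior of the shock. Instead we show that, modulo translation, a solution of the linearized steady equation is controlled by its source and its five fluxes (Lemma \ref{core2}). Symmetry enters only through the five slow modes at each end, and the Green function is estimated on unit space-time boxes, where its singularities are invisible.

Several ideas are borrowed. The combination of a tracked shift, Green function bounds and a damping estimate is that of \cite{ZH,MaZ1,MaZ2}. The low-frequency estimate is modeled on \cite{GMWZ}, and the formula for $\delta_\infty$ is Liu's \cite{Li}. We also use velocity averaging \cite{GLPS}, enlargement of the function space in the spirit of \cite{GMM}, a far-field/core decomposition as in \cite{LS}, and the instability bootstrap of \cite{GS}.

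Sections \ref{s:end} and \ref{s:prof} treat the linearization about the endstates and about the profile, and Section \ref{s:green} bounds the planar Green function. Theorem \ref{main} is proved in Section \ref{s:proof} and Theorem \ref{conv} in Section \ref{s:conv}. Section \ref{s:disc} lists some open problems. Standard estimates are collected in two appendices.

\section{Linearization about the endstates}\label{s:end}

Constants in $\lesssim$ depend only on $\bF$ and $b$, and $\theta$ denotes various small positive constants. We write
$$
\zeta=(\lambda,\eta),\qquad\rho=|\zeta|,\qquad D_\zeta=\lambda+i\eta\cdot\tilde\xi .
$$
For a weight $w(x)$, $\|f\|_w$ is the norm of $wf$ in $L^2(\R;\V)$ or $L^2(\R;\C^N)$, and $\|g\|'_w$ is the norm of $wg$ in $L^2(\R;\V')$. The corresponding spaces are called $L^2_w$. A number $s$ as subscript stands for $w=e^{s|x|}$, and no subscript for $w=1$.

Multiplication by $\xi_j$ is bounded from $\V$ to $\V'$. The following facts are proved in Appendix \ref{a:coll}. First,
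\be\label{bil}
|Q(f,g)|_{\V'}+|Q^+(f,g)|_{\V'}\lesssim|f|_\V|g|_\bH+|f|_\bH|g|_\V .
\ee
Second, for $x\in[-\infty,\infty]$ we have $L(x)=-\nu+K(x)$, where $\nu=\nu_{\bF(x)}\ge\nu_0\br\xi$ with $\nu_0>0$, and $K(x):\V\to\V'$ is compact. Indeed, for each $\theta>0$ there are finitely many $\phi_i\in C_c^\infty(\{\xi_1\ne0\})$, independent of $x$, with
\be\label{K}
|K(x)h|_{\V'}+|Q^+(\bF(x),h)|_{\V'}\le\theta|h|_\V+\sum_i|\br{\phi_i,h}|,\qquad \br{\phi,h}:=\int\phi h\,d\xi .
\ee
Third, for $\zeta\in\cZ$ and $k\in\R$,
\be\label{av}
|\br{\phi_i,h}|\le C_{\phi_i}(1+\rho+|k|)^{-1/2}\,|(1+D_\zeta+ik\xi_1)h|_{\V'} .
\ee

In this section $M$ is either endstate and $L=L(\pm\infty)$; subscripts $\pm$ are added when needed. Define $\V_M,\V_M'$ with $M^{-1}$ in place of $e^{b|\xi|^2}$. They are dense in $\V,\V'$. We use the classical facts \cite{Gl,MZ} that $K:\V_M\to\V_M'$ is compact, that $L:\V_M\to\V'_M$ has kernel $\cN_M=\operatorname{span}\{(1,\xi,|\xi|^2)M\}$ and range $\ker U$, and that
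\be\label{coer}
-(Lh,h)_M\gtrsim|Lh|_{\V_M'}^2,\qquad (f,g)_M:=\int f\bar gM^{-1}d\xi .
\ee
The matrices $A_j=U\xi_j(U|_{\cN_M})^{-1}$ are the Euler flux Jacobians; put $\tilde A=(A_2,A_3)$. The eigenvalues $a_j$ of $A_1$ are $v-c,v,v,v,v+c$. All are positive at $M_-$, and exactly one is negative at $M_+$. In particular $\Phi_0=(J|_{\cN_M})^{-1}$ exists. Let
$$
P(z,\zeta)=z\xi_1+D_\zeta-L:\V\to\V' .
$$

\begin{lemma}\label{pencil}
{\rm(i)} For $(k,\zeta)\in\R\times\cZ$, $(k,\zeta)\neq0$, the operator $P(ik,\zeta)$ is invertible. The inverse is bounded outside each neighborhood of the origin.

{\rm(ii)} There are $\eps_0\in(0,\nu_0/2)$, $\rho_0>0$ and bounded analytic functions
$$
\Phi:\C^5\to\V_M,\qquad\Psi:\V'\to\C^5,\qquad\cH:\C^5\to\C^5,\qquad\cE:L^2_w(\V')\to L^2_w(\V)
$$
of $|\zeta|<\rho_0$ with the following properties, uniformly for weights with $|w'|\le\eps_0w$. We have $J\Phi=I$, $P(z,\zeta)\Phi=\xi_1\Phi(z-\cH)$ and $P(\partial_x,\zeta)\cE=1-\xi_1\Phi\Psi$. If $f\in L^2_w(\V)$ and $P(\partial_x,\zeta)f=g\in L^2_w(\V')$, then
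\be\label{split}
f=\Phi q+\cE g,\qquad q=\Psi\xi_1f,\qquad q'=\cH q+\Psi g .
\ee
At $\zeta=0$ we have $\Phi=\Phi_0$, $\Psi=U$ and $J\cE=0$. Finally,
$$
\cH=\cH_0(\zeta)+O(\rho^2),\qquad \cH_0(\zeta):=-(\lambda+i\eta\cdot\tilde A)A_1^{-1}.
$$
\end{lemma}

\begin{proof}
(i) In both pairs of spaces $P(ik,\zeta)$ is an isomorphism minus a compact operator, so it is Fredholm of index zero. A null vector $h\in\V_M$ has $Lh=0$ by \eqref{coer}. Then $(D_\zeta+ik\xi_1)h=0$, so $h=0$. The range in $\V'$ is therefore closed and contains $\V_M'$, and $P(ik,\zeta)$ is invertible. The same reasoning shows that $L:\V\to\V'$ has range $\ker U$ and kernel $\cN_M$. For large $\rho+|k|$, \eqref{K} and \eqref{av} give $\|K(\nu+D_\zeta+ik\xi_1)^{-1}\|\le\frac12$, which yields the uniform bound.

(ii) The map $z\xi_1-L:\ker J\to\ker U$ is an isomorphism for $z=0$, hence for small $z$. Since $UP(z,0)=zJ$, it follows that $P(z,0)^{-1}-z^{-1}\Phi_0U$ is analytic at $0$ and is annihilated by $J$. By this and (i), we may choose $\eps_0$ and then $\rho_0$ so that $P^{-1}$ is bounded for $|\Re z|\le2\eps_0$, $|z|\ge\eps_0$, $|\zeta|<\rho_0$. Put
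$$
\Pi=\frac1{2\pi i}\oint_{|z|=\eps_0}P^{-1}\xi_1\,dz,\qquad\tilde\Pi=\frac1{2\pi i}\oint_{|z|=\eps_0}\xi_1P^{-1}dz .
$$
By the spectral decomposition of linear pencils \cite[Thm.~IV.1.1]{GGK}, these are projections with $P\Pi=\tilde\Pi P$, $\xi_1$ maps the range of $\Pi$ isomorphically onto that of $\tilde\Pi$, and $P:\ker\Pi\to\ker\tilde\Pi$ is invertible inside the circle. At $\zeta=0$, $\Pi=\Phi_0J$ and $\tilde\Pi=\xi_1\Phi_0U$, so the rank is five. The same construction in $\V_M$ gives a restriction of $\Pi$ that also has rank five. Hence $\Phi=\Pi\Phi_0(J\Pi\Phi_0)^{-1}$ is analytic with values in $\V_M$.

Define $\Psi$ by $\tilde\Pi=\xi_1\Phi\Psi$ and $\cH$ by $P\Phi=\xi_1\Phi(z-\cH)$. Applying $U$ gives $\cH=-UD_\zeta\Phi$, whence the expansion. Let $\cE$ be the Fourier multiplier with symbol $P^{-1}(1-\tilde\Pi)$. This symbol is analytic and bounded for $|\Re z|\le2\eps_0$. So $\cE$ has norm $O(e^{-2\eps_0N})$ between unit intervals at distance $N$, and is bounded on $L^2_w$ by Schur's test. The identities \eqref{split} hold for the symbols. They hold therefore for compactly supported $f$, and in general by truncation.
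\end{proof}

From now on $\rho_0$ is decreased whenever needed. The entropy flux of the slow modes is the Hermitian form $S[q]=(\xi_1\Phi q,\Phi q)_M$. At $\zeta=0$ it has the signature of $A_1$, so $S_-$ is positive definite.

\begin{lemma}\label{slow}
Let $\zeta\in\cZ$ and $0<\rho<\rho_0$.

{\rm(i)} If $\cH q=zq$ and $|q|=1$, then $S[q]\Re z\le-\theta\rho^2$, so $|\Re z|\gtrsim\rho^2$. The matrix $\cH_-$ has no eigenvalue with $\Re z>0$, and $\cH_+$ has exactly one, $z_*$.

{\rm(ii)} $|e^{x\cH_-}|\lesssim e^{-\theta\rho^2x}$ for $x\ge0$.

{\rm(iii)} If $q\in H^1(\R)$ and $q'=\cH q+s$, then $\rho^2\|q\|^2\lesssim\int|s||q|+\|s\|^2$.
\end{lemma}

\begin{proof}
Since $L\Phi=D_\zeta\Phi+\xi_1\Phi\cH$, \eqref{coer} shows that solutions of $q'=\cH q+s$ satisfy
\be\label{flux}
(S[q])'\le-\theta|L\Phi q|_{\V'_M}^2+C|s||q| .
\ee
We claim that on every interval $I$ of length $1/\rho$,
\be\label{obs}
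\rho^2\int_I|q|^2\lesssim\int_I\big(|L\Phi q|^2_{\V_M'}+|s|^2\big).
\ee
Otherwise, rescale $I$ to $[0,1]$ and pass to a limit with $\rho\to0$ and $\zeta/\rho\to\hat\zeta$. We obtain a nonzero solution of $q'=\cH_0(\hat\zeta)q$ lying in the kernel of $D_{\hat\zeta}\Phi_0+\xi_1\Phi_0\cH_0(\hat\zeta)$. Its values span an invariant subspace, which contains an eigenvector $q_0$, with eigenvalue $z$, say. Then $(D_{\hat\zeta}+z\xi_1)\Phi_0q_0=0$, which is impossible because $\hat\zeta\neq0$.

Summing \eqref{obs} and integrating \eqref{flux} gives (iii). Applying both to $e^{zx}q$ gives the inequality in (i). The eigenvalue count is then constant in $\zeta$, and can be read off at $\eta=0$, $\lambda>0$, where $z\sim-\lambda/a_j$. When $s=0$, $S_-[q]$ is nonincreasing and drops by a factor $1+\theta\rho$ on each $I$. This gives (ii).
\end{proof}

The next lemma is the uniform inviscid stability of ideal-gas shocks \cite{Er,Ma}, in the form needed here. Let $l(\zeta)$ be a unit left eigenvector of $\cH_+$ for $z_*$, and let $B(\zeta)=UD_\zeta(M_+-M_-)$.

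\begin{lemma}\label{lop}
For $\zeta\in\cZ$ and $0<\rho<\rho_0$, we have $|l(\zeta)B(\zeta)|\gtrsim\rho$. In particular $U(M_+-M_-)$ is not in the span of the eigenvectors of $A_1^+$ with positive eigenvalues.
\end{lemma}

\begin{proof}
Drop the subscript $+$, and put $r=v_-/v$, $\mu=v/c$, $\Delta=p_+-p_->0$. The Rankine--Hugoniot relations give $1<r<4$, $\mu^2=3/(4r-1)\in(\frac15,1)$, and
$$
B(\zeta)=\Delta\big(\lambda/(rv^2),\,0,\,i\eta,\,\lambda\big).
$$
If the lemma fails, a limit as $\rho\to0$ gives $\zeta$ with $|\zeta|=1$ and an eigenvalue $z$ of $\cH_0(\zeta)$, with left and right eigenvectors $l,q$, such that $lB(\zeta)=0$. By Lemma \ref{slow}(i), the limiting form satisfies $S[q]\le0$.

Use as coordinates of $W\in\C^5$ the linearized pressure, velocity and entropy $(\dot p,\dot{\mathbf v},\dot e)$, so that
$$
\dot p=\tfrac23\big(W_4-vW_1+\tfrac12v^2W_0\big),\qquad\varrho\dot{\mathbf v}=(W_1-vW_0,W_2,W_3).
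$$
With $\sigma=\lambda+vz$ and $\mathbf k=(z,i\eta)$, the matrix $\lambda+i\eta\cdot\tilde A+zA_1$ acts by
$$
(\dot p,\dot{\mathbf v},\dot e)\mapsto(\sigma\dot p+\varrho c^2\mathbf k\cdot\dot{\mathbf v},\ \sigma\dot{\mathbf v}+\mathbf k\dot p/\varrho,\ \sigma\dot e).
$$
It annihilates $W=A_1^{-1}q$, and $l$ annihilates its range. Gaussian integration gives, for some $C_0>0$,
\be\label{S0}
T_+S[q]=v\Big(\frac{|\dot p|^2}{\varrho c^2}+\varrho|\dot{\mathbf v}|^2+C_0|\dot e|^2\Big)+2\Re(\dot p\,\overline{\dot v_1}).
\ee
If $\sigma=0$, then $\mathbf k\ne0$, so $\dot p=0$ and $S[q]>0$. Hence $\sigma\ne0$. It follows that $\dot e=0$, $\varrho\dot{\mathbf v}=-\mathbf k\dot p/\sigma$ and $\sigma^2=c^2(z^2-|\eta|^2)$, and that $l$ is a multiple of the functional $\sigma\dot p-\varrho c^2\mathbf k\cdot\dot{\mathbf v}$.

Put $\tau=cz/\sigma$, so that $\lambda=\sigma(1-\mu\tau)$ and $c^2|\eta|^2=\sigma^2(\tau^2-1)$. Then
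$$
0=\frac{2r+1}{3r}\lambda\sigma+\frac{c^2\lambda z}{rv}+c^2|\eta|^2=\frac{r-1}{3r}\,\sigma^2\,(3\tau^2+2\mu\tau-1).
$$
The last factor is positive at $\tau=-1$, negative at $\tau=0$, and equal to $5\mu^2-1>0$ at $\tau=\mu$. So $\tau$ is real and $-1<\tau<\mu$. Consequently $\sigma$ and $z$ are imaginary, and $\mathbf k/\sigma$ is a real vector of length $1/c$. Now \eqref{S0} gives $T_+S[q]=2|\dot p|^2(\mu-\tau)/(\varrho c)>0$, a contradiction.

The last assertion follows by taking $\eta=0$ and $\lambda\downarrow0$.
\end{proof}

\section{Linearization about the profile}\label{s:prof}

Let $\cT=\xi_1\partial_x-L(x)$, so that $\lambda-\cL_\eta=D_\zeta+\cT$. Call a weight \emph{admissible} if $w(0)=1$ and $|w'|\le\eps_0w$. The weights $w_N=\exp(\eps_0\min(|x|,2N-|x|))$ are admissible, decay at infinity, and increase to $e^{\eps_0|x|}$ as $N\to\infty$. We shall often use the identities
\be\label{mom}
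(Jf)'=U\cT f,\qquad\partial_x\br{\phi_i,f}=\br{\phi_i/\xi_1,\cT f+Lf}.
\ee

\begin{lemma}\label{core}
There are $R$ and finitely many $\phi_i\in C_c^\infty(\{\xi_1\ne0\})$ such that, for all admissible $w$ and $f\in L^2_w(\V)$,
\be\label{core1}
\|f\|_w\lesssim\|\cT f\|'_w+\|Jf\|_w+\sum_i\|\br{\phi_i,f}\|_{L^2(-R,R)} .
\ee
\end{lemma}

\begin{proof}
Multiplying $\xi_1f'+\nu f=\cT f+Kf$ by $w^2e^{b|\xi|^2}\bar f$ gives $\|f\|_w\lesssim\|\cT f\|'_w+\|Kf\|'_w$. Let $\chi_R=\chi(\pm x/R)$, where $\chi$ is smooth, $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$. Then
$$
P_\pm(\partial_x,0)\chi_Rf=\chi_R\cT f+\xi_1\chi_R'f+\chi_R(L-L_\pm)f .
$$
So \eqref{split} gives $\|\chi_Rf\|_w\lesssim\|Jf\|_w+\|\cT f\|'_w+o(1)\|f\|_w$ as $R\to\infty$. Use this to bound $Kf$ on $|x|>R$, use \eqref{K} on $|x|<R$, and absorb the small terms.
\end{proof}

The following is a version, in the present weaker norm, of the decay and smoothing theorems of \cite{PZ,NZ}. The bootstrap follows \cite{NZ}.

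\begin{proposition}\label{smooth}
$\bF\in C^\infty(\R;\V)$, and $|\partial_x^j(\bF-M_\pm)|_\V\le C_je^{-\eps_0|x|}$ for $\pm x\ge0$ and all $j\geq0$.
\end{proposition}

\begin{proof}
Let $\Delta_\tau$ be the forward difference. The bounded function $f=\Delta_\tau\bF/\tau$ satisfies $Jf=0$ and $\cT f=Q(\Delta_\tau\bF,f)$. Also $\br{\phi_i,\bF}$ is Lipschitz, and $\Delta_\tau\bF\to0$ uniformly. So \eqref{core1} bounds $\|f\|_{w_N}$ uniformly in $N$ and small $\tau$. Hence $\bF'\in L^2_{\eps_0}$.

Suppose that $\bF',\dots,\bF^{(j)}\in L^2_{\eps_0}$, and let $G=\bF^{(j)}$. Then $JG=0$, $\br{\phi_i,G}\in H^1$, and
$$
\cT\Delta_\tau G=2Q(\Delta_\tau\bF,G(\cdot+\tau))+\Delta_\tau\sum_{0<i<j}\binom jiQ(\bF^{(i)},\bF^{(j-i)}).
$$
If $j\ge2$, derivatives of order less than $j$ are bounded, so the right side is $O(\tau)$ in $L^2_{\eps_0}$. If $j=1$, it is $O(\tau^{1/2})$, whence $\|\Delta_\tau G\|_{\eps_0}\lesssim\tau^{1/2}$ by \eqref{core1}. The inequality
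$$
\|h\|_{L^4}^4\lesssim\|h\|_{L^2}^2\sup_{\tau>0}\tau^{-1}\|\Delta_\tau h\|_{L^2}^2
$$
for Hilbert space-valued functions \cite[Lemma A.2]{NZ} then gives $e^{\eps_0\br x}\bF'\in L^4$. So the right side is $O(\tau)$ in this case too. By \eqref{core1}, $\bF^{(j+1)}\in L^2_{\eps_0}$. Induction and Sobolev embedding finish the proof.
\end{proof}

Let $\cL=-\xi_1\partial_x-\tilde\xi\cdot\nabla_y+L(x)$. For $s=0,1,2$ and $g\in L^2(0,T;H^s(\V'))$, the problem $(\partial_t-\cL)f=g$, $f(0)=0$, has a unique solution $f=\cS g$ in $C([0,T];H^s(\bH))\cap L^2(0,T;H^s(\V))$. This follows by iteration about the explicitly solvable operator $\partial_t+\xi\cdot\nabla+\nu$, using \eqref{K} and a weight $e^{-\gamma t}$ with $\gamma$ large.

On the box $[n,n+1]\times I_m$, $n\geq0$, we use the norms
\begin{align*}
|u|_{n,m}&=\|u\|_{L^2L^2\V},& [u]_{n,m}&=\|u\|_{L^\infty H^2\bH}+\|u\|_{L^2H^2\V},\\
|g|'_{n,m}&=\|g\|_{L^2L^2\V'},& [g]'_{n,m}&=\|g\|_{L^2H^2\V'} .
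\end{align*}
For a function $\delta(t,y)$, $[\delta]_{n,m}$ is the supremum on the box of its $y$-derivatives of order at most two. It does not depend on $m_1$.

\begin{lemma}[Damping]\label{damp}
There is $\eps_1>0$ such that, for $g\in L^2_{loc}([0,\infty);H^2(\V'))$ and $u=\cS g$,
$$
[u]_{n,m}\lesssim\sum_{n',m'}e^{-\eps_1|(n,m)-(n',m')|}\big(|u|_{n',m'}+[g]'_{n',m'}\big).
$$
Also $\|u\|_{\cY_T}\lesssim\|u\|_{L^2(0,T;L^2\V)}+\|g\|_{L^2(0,T;H^2\V')}$, uniformly in $T$.
\end{lemma}

\begin{proof}
Let $h=\cS\tilde g$ on $[0,T]$ and $E=\|h\|_{L^\infty L^2\bH}+\|h\|_{L^2L^2\V}$. With norms in $L^2L^2\V'$, the energy estimate gives $E\lesssim\|\tilde g\|+\|Kh\|$. Extend $h$ by zero for $t<0$, and by the flow of $\partial_t+\xi\cdot\nabla+\br\xi$ for $t>T$. Then $\|(1+\partial_t+\xi\cdot\nabla)h\|\lesssim E+\|\tilde g\|$ on the whole time axis. By \eqref{av}, the part of $\br{\phi_i,h}$ with spatial frequencies above $N$ has $L^2$ norm at most $C_{\phi_i}N^{-1/2}(E+\|\tilde g\|)$. Taking $\theta$ small in \eqref{K} and then $N$ large, we get
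$$
E\lesssim\|\tilde g\|+\|h\|_{L^2(0,T;H^{-1}\V)},
$$
uniformly in $T$. Apply this successively to the spatial derivatives of order $0,1,2$ of $wu$. Here either $w=1$, or $w=\exp(-\eps_1\br{(t,x,y)-(n,m)})$ and $T=n+1$. Commutators with $L(x)$ are of lower order by Proposition \ref{smooth}. The function $w^{-1}(\partial_t+\xi\cdot\nabla)w$ and its derivatives are $O(\eps_1\br\xi)$, so the corresponding terms are absorbed for small $\eps_1$.
\end{proof}

We now fix $\eps=\frac14\min(\eps_0,\eps_1)$, and take $\rho_0$ so small that $|\cH_\pm|\le\eps/2$. We also fix a functional $\Lambda f=\iint\varphi f\,d\xi\,dx$, with $\varphi\in C_c^\infty$ real and $\Lambda\bF'=1$, and smooth cutoffs $\chi_\pm$ equal to $1$ for $\pm x\ge-1$ and to $0$ for $\pm x\le-2$.

\begin{lemma}\label{core2}
Assume {\rm(D2)}. For $s=\pm\eps$ and $f\in L^2_s(\V)$, we have $\|f\|_s\lesssim\|\cT f\|'_s+\|Jf\|_s+|\Lambda f|$.
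\end{lemma}

\begin{proof}
Otherwise there are $f_j$ of norm one for which the right side tends to zero. By \eqref{mom}, the moments $\br{\phi_i,f_j}$ are precompact in $L^2(-R,R)$. So by \eqref{core1} a subsequence converges to some $f\ne0$ with $\cT f=0$, $Jf=0$ and $\Lambda f=0$. Applying \eqref{core1} with the weights $w_N$ shows that $f\in L^2_{\eps_0}$. This contradicts (D2).
\end{proof}

\begin{lemma}\label{fred}
For $\zeta\in\cZ\setminus\{0\}$, the operator $D_\zeta+\cT$ is Fredholm of index zero from $\{f\in L^2(\V):\xi_1f'\in L^2(\V')\}$ to $L^2(\V')$. For large $\rho$ it is invertible, and its inverse $R(\zeta):L^2(\V')\to L^2(\V)$ is uniformly bounded. Under {\rm(D1)}, $R(\zeta)$ exists and is bounded outside each neighborhood of $\zeta=0$.
\end{lemma}

\begin{proof}
The operator $R_0=(D_\zeta+\xi_1\partial_x+\nu)^{-1}$ has norm at most $1/\nu_0$, and $f=R_0g$ satisfies $(1+D_\zeta+\xi_1\partial_x)f=g+(1-\nu)f$. By \eqref{K} and \eqref{av}, $\|KR_0\|\le\frac12$ for large $\rho$. This proves the second assertion.

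For fixed $\zeta\ne0$, repeat the proof of Lemma \ref{core} with $w=1$, using Lemma \ref{pencil}(i) in place of \eqref{split}. This bounds $\|f\|$ by $\|(D_\zeta+\cT)f\|'$ and the compact terms $\|\br{\phi_i,f}\|_{L^2(-R,R)}$. Thus the operator is semi-Fredholm, and its index is constant on the connected set $\cZ\setminus\{0\}$. The last assertion follows by continuity of the inverse.
\end{proof}

The next estimate is the heart of the three-dimensional theory. It is uniform through glancing frequencies.

\begin{proposition}\label{low}
Assume {\rm(D2)}. Let $\zeta\in\cZ$ with $\rho>0$ sufficiently small, and let $f\in L^2(\V)$ satisfy $(D_\zeta+\cT)f=g_1+g_2$. Write $f=\rho^{-1}\beta\bF'+h$ with $\Lambda h=0$. Then $h=h^\flat+h^\sharp$, where
$$
|\beta|+\|h\|_{-\eps}+\rho\|h^\flat\|+\|\partial_xh^\flat\|+\|h^\sharp\|\lesssim\cN:=\|g_1\|'+\rho^{-1}\|Ug_1\|+\|g_2\|'_\eps .
$$
\end{proposition}

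\begin{proof}
Let $Y=|\beta|+\|h\|_{-\eps}$ and $g=g_1+g_2$. We have $\cT h=g-D_\zeta h-\beta\rho^{-1}D_\zeta\bF'$, and hence
\be\label{Jh}
(Jh)'=U(g-D_\zeta h)-\beta\rho^{-1}UD_\zeta\bF' .
\ee
Integrating from $0$ gives $\|Jh\|_{-\eps}\lesssim|Jh(0)|+|\beta|+\cN+\rho Y$. So by Lemma \ref{core2},
\be\label{Y}
Y\lesssim|Jh(0)|+|\beta|+\cN .
\ee

Next, $P_\pm(\partial_x,\zeta)\chi_\pm h=\chi_\pm g_1+\tilde g_\pm$, where $\|\tilde g_\pm\|'_\eps\lesssim Y+\cN$ by Proposition \ref{smooth}. Thus $q_\pm=\Psi_\pm\xi_1\chi_\pm h$ satisfies $q_\pm'=\cH_\pm q_\pm+s_1+s_2$ with
\be\label{s12}
\|s_1\|\lesssim\rho\cN,\qquad\|s_2\|_\eps\lesssim Y+\cN ;
\ee
here we used $\Psi=U+O(\rho)$. Let $R$ be large. We write $\mathsf e$ for quantities bounded by $Ce^{-\eps R}Y+C_R(\cN+\rho Y)$, with $C$ independent of $R$. Choose points with $\pm x_\pm\in[R,R+1]$ and $|h(x_\pm)|_\V\le C_RY$, so that $q_\pm(x_\pm)=Jh(x_\pm)+\mathsf e$.

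Integrate the equation for $q_-$ from $-\infty$, and the scalar equation for $lq_+$ from $+\infty$. By Lemma \ref{slow}(i)--(ii), both kernels are $O(e^{-\theta\rho^2|x|})$. They are therefore bounded, with $L^2$ norm $O(1/\rho)$, and \eqref{s12} gives
$$
Jh(x_-)=\mathsf e,\qquad l\,Jh(x_+)=\mathsf e .
$$
On the other hand, \eqref{Jh} gives $Jh(x_+)-Jh(x_-)=-\beta\rho^{-1}B(\zeta)+\mathsf e$. By Lemma \ref{lop}, $\beta=\mathsf e$. Then $Jh(0)=\mathsf e$ by \eqref{Jh}, and $Y=\mathsf e$ by \eqref{Y}. Taking $R$ large and then $\rho$ small, we conclude that $Y\lesssim\cN$.

Now Lemma \ref{slow}(iii) gives
$$
\rho^2\|q_\pm\|^2\lesssim\rho\cN\|q_\pm\|+\|s_2\|_\eps\|q_\pm\|_{-\eps}+\cN^2\lesssim\rho\cN\|q_\pm\|+\cN^2 .
$$
So $\rho\|q_\pm\|+\|q_\pm'\|\lesssim\cN$. Take $h^\flat=\Phi_+q_++\Phi_-q_-$. By \eqref{split}, the remainder is the sum of $(1-\chi_+-\chi_-)h$ and the terms $\cE_\pm(\chi_\pm g_1+\tilde g_\pm)$, all of norm $O(\cN)$.
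\end{proof}

\section{The planar Green function}\label{s:green}

We first define the shift, in either dimension. Fix a real $\kappa\in C_c^\infty((0,1)\times\R^{d-1})$ with integral one. Given $g$, let $f=\cS g$, extended by zero for $t<0$, and put
\be\label{ud}
\delta=-\kappa*_{t,y}\Lambda f,\qquad u=f+\delta\bF' .
\ee
Then $\delta$ is smooth, $\delta(0)=0$, and
\be\label{ueq}
u=\cS(g+D\delta\,\bF'),\qquad D:=\partial_t+\tilde\xi\cdot\nabla_y .
\ee
A hat denotes the Laplace--Fourier transform in $(t,y)$. Under (D1), Lemma \ref{fred} and the Paley--Wiener theorem show that $\hat f=R(\zeta)\hat g$ for $\Re\lambda>0$, provided $e^{-\gamma t}g\in L^2$ for all $\gamma>0$.

In the rest of this section $d=1$ and (D1)--(D2) hold. Let $\mathcal A$ be the set of all speeds $|a_j^\pm|$, and let
$$
\Gamma(N,m,m')=\sum_\tau\Big(1+\frac{(N-\tau)^2}{\br N}\Big)^{-1},\qquad
\tau\in\Big\{\frac{|m-m'|}a,\ \frac{|m|}a+\frac{|m'|}{a'}:\ a,a'\in\mathcal A\Big\}.
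$$
The numbers $\tau$ include the travel times of all direct and scattered waves. Elementary summation gives
\be\label{sum}
\Gamma\lesssim1,\qquad\sum_m\Gamma+\sum_{m'}\Gamma\lesssim\br N^{1/2},\qquad\sum_{N\geq0}\br N^{-1/2}\Gamma\lesssim1 .
\ee

\begin{proposition}\label{green}
Let $g$ be supported in $n'\le t\le n'+1$, and suppose one of the following.

{\rm(a)} $g$ is supported in $x\in I_{m'}$. Put $G=|g|'_{n',m'}$. Let $k=1$ if $Ug=0$, and $k=0$ otherwise.

{\rm(b)} $\int Ug\,dx=0$ for a.e.\ $t$. Put $G=\|g\|_{L^2_tL^2_\eps(\V')}$, $m'=0$ and $k=1$.

\noindent Then, for $N=n-n'\ge0$,
$$
|u|_{n,m}\lesssim\br N^{-\frac{1+k}2}\Gamma(N,m,m')G,\qquad[\dot\delta]_n\lesssim\br N^{-\frac{1+k}2}\Gamma(N,0,m')G .
$$
If $k=1$, then also $[\delta]_n\lesssim\br N^{-1/2}\Gamma(N,0,m')G$.
\end{proposition}

\begin{proof}
1. ({\it Slow modes}). The matrix $\cH_\pm/\lambda$ is analytic and equals $-A_1^{-1}$ at $\lambda=0$. By the symmetries $\xi_2\to-\xi_2$ and $\xi_3\to-\xi_3$, it splits into two scalar blocks and a $3\times3$ block with distinct eigenvalues. Hence $\Phi e^{x\cH}\Psi=\sum_je^{z_jx}r_jl_j$, with $z_j$, $r_j$, $l_j$ analytic in $\lambda$. Here $Jr_j(0)$ is an eigenvector of $A_1$ for $a_j$, and $l_j(0)$ vanishes on $\ker U$. By Lemma \ref{slow}(i),
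\be\label{vt}
\vartheta_j:=-a_jz_j=\lambda+O(\lambda^2),\qquad\Re\vartheta_j\gtrsim|\lambda|^2\quad\text{for }\Re\lambda\ge0 .
\ee
The constant-coefficient resolvents are thus
$$
R_\pm=\cE+\sum_jG_j,\qquad
G_jg(x)=\operatorname{sgn}(a_j)\int_{a_j(x-x')>0}e^{z_j(x-x')}r_jl_jg(x')\,dx' .
$$

\smallskip
2. ({\it Localized sources}). Let $\sum^{\rm out}$ denote summation over the four modes at $M_+$ with $a_j>0$. Consider
$$
\cM(\lambda)(\beta,\alpha,h)=\beta\bF'+(\lambda+\cT)\Big(h+\chi_+\sum\nolimits^{\rm out}\alpha_je^{z_jx}r_j\Big),
$$
where $\beta\in\C$, $\alpha\in\C^4$, $h\in L^2_\eps(\V)$, $\xi_1h'\in L^2_\eps(\V')$ and $\Lambda h=0$. By Proposition \ref{smooth}, $\cM(\lambda)$ maps into $L^2_\eps(\V')$ and is analytic near $\lambda=0$. If $\cM(0)(\beta,\alpha,h)=g$, then
\be\label{mass}
\int Ug\,dx=\beta\,U(M_+-M_-)+\sum\nolimits^{\rm out}\alpha_jJr_j(0).
\ee
By Lemma \ref{lop}, $|\beta|+|\alpha|\lesssim\|g\|'_\eps$, and so $\|\cT h\|'_\eps\lesssim\|g\|'_\eps$. Integrating \eqref{mom} from $\pm\infty$ bounds $\|Jh\|_\eps$, and Lemma \ref{core2} then bounds $\|h\|_\eps$. Thus $\cM(\lambda)$ is uniformly bounded below near $\lambda=0$.

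It is onto for small $\lambda>0$. Indeed, let $g\in L^2_\eps$ and $f=R(\lambda)g$, and apply \eqref{split} to $\chi_\pm f$; the sources lie in $L^2_\eps$. On $\pm x>0$, $f$ is therefore an $L^2_\eps$ function plus a combination of the $e^{z_jx}r_j$. Since $f\in L^2$, only the outgoing modes at $+\infty$ can occur. Subtracting a multiple of $\bF'$ from the $L^2_\eps$ part gives the required form.

By the method of continuity, $\cM(\lambda)$ is invertible for all small $\lambda$. Hence, for small $\lambda\ne0$ with $\Re\lambda\ge0$ and $g\in L^2_\eps$,
\be\label{Rloc}
R(\lambda)g=\lambda^{-1}\beta\bF'+h+\chi_+\sum\nolimits^{\rm out}\alpha_je^{z_jx}r_j,
\ee
where $(\beta,\alpha,h)=\cM(\lambda)^{-1}g$ is analytic at $\lambda=0$. By \eqref{mass}, $\beta$ and $\alpha$ vanish at $\lambda=0$ whenever $\int Ug\,dx=0$.

\smallskip
3. ({\it Distant sources}). Let $g$ be supported in $I_{m'}$. Choose the sign $+$ if $m'\ge0$, and $-$ otherwise. Then $\chi_\pm g=g$, and so
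\be\label{Rfar}
Rg=\chi_\pm R_\pm g-RWg,\qquad W=\big(\xi_1\chi_\pm'-\chi_\pm(L-L_\pm)\big)R_\pm .
\ee
The operator in parentheses is $O(e^{-\eps_0|x|})$. If $a_jm'\ge0$, then $G_jg$ vanishes for $|x|<|m'|-1$. Consequently
$$
W=W_0+\sum_{a_jm'<0}e^{-z_jm'}W_j,
$$
where $W_0$ and $W_j$ are analytic near $\lambda=0$ as maps into $L^2_\eps$, with norms $O(e^{-\eps|m'|})$ and $O(1)$ respectively. If $Ug=0$, then at $\lambda=0$ we have $G_jg=0$, $W_jg=0$ and $UW_0g=\chi_\pm'J\cE g=0$.

\smallskip
4. ({\it Low frequencies}). By \eqref{ud}, $\hat u=\mathcal U(\lambda)\hat g$ with $\mathcal U=R-\hat\kappa\bF'\Lambda R$. Since $\hat\kappa(0)=1$, the pole in \eqref{Rloc} cancels. Insert \eqref{Rloc} into \eqref{Rfar} in case (a), use \eqref{Rloc} directly in case (b), and restrict the output to $I_m$. Near $\lambda=0$, $\mathcal U$ is then a sum of boundedly many terms of the forms
\be\label{terms}
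e^{-\eps|m-m'|}\,\mathsf b,\qquad\lambda^ke^{-|m-m'|\vartheta_j/|a_j|}\,\mathsf b,\qquad\lambda^k\pi(m)\pi'(m')\,\mathsf b .
\ee
Here $\mathsf b(\lambda)$ is an analytic operator, bounded uniformly in $m,m'$. Each of $\pi,\pi'$ is either $e^{-|\cdot|\vartheta_j/|a_j|}$ or $e^{-\eps|\cdot|}$, and at least one is of the first kind.

The factor $\lambda$ for $k=1$ arises as follows. A direct or incoming wave carries $l_jg$, which vanishes at $\lambda=0$. Every other term of the third form is an outgoing wave generated by $W_0g$, or by $g$ itself in case (b). That source has zero total mass at $\lambda=0$, so $\alpha=O(\lambda)$.

The symbol $-\lambda\hat\kappa\Lambda R$ of $\dot\delta$ has the form \eqref{terms} with $m=0$, and so does that of $\ddot\delta$. If $k=1$, the terms making up $\beta$ vanish at $\lambda=0$ for the same reasons. The symbol of $\delta$ then has the form \eqref{terms} with $m=0$ and $k=0$.

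\smallskip
5. ({\it Conclusion}). For fixed $m,m'$, these symbols are bounded and continuous on $\Re\lambda\ge0$ and analytic inside. So they act as Fourier multipliers on $\lambda=i\omega$. Split each with a smooth cutoff $\phi(\omega)$ equal to $1$ near $0$ and supported where \eqref{terms} holds.

On the support of $1-\phi$, $R(i\omega)$ is bounded. By perturbation it remains bounded with the weight $e^{\theta|x-m'|}$ for small $\theta$, and so do its derivatives, which are multiples of its powers. By Lemma \ref{osc}(i), this part and the first terms in \eqref{terms} contribute $O(\br N^{-2}e^{-\theta|m-m'|})$. That is $O(\br N^{-1}\Gamma)$.

The other terms are bounded by \eqref{vt} and Lemma \ref{osc}(ii). A factor $e^{-\eps|m|}$ or $e^{-\eps|m'|}$ allows us to add $|m|/a$ or $|m'|/a'$ to the travel time. Finally, $L^2$ bounds on a scalar function and its derivative over a unit interval give the stated supremum bounds.
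\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{main}]
1. ({\it Reformulation}). Let $f_0=F_0-\bF$, and let $f^0$ solve $(\partial_t+\xi\cdot\nabla+\br\xi)f^0=0$ with data $f_0$. Since $e^{-\br\xi t/2}\le e^{-(t+|\xi|t)/4}$, the explicit formula gives
\be\label{f0}
[f^0]_{n,m}\lesssim\sum_{m'}e^{-(n+|m-m'|)/4}\|f_0\|_{H^2(I_{m'};\bH)} .
\ee
We seek $F=\bF_\delta+\tilde u$, where $\bF_\delta=\bF(x-\delta)$ and $\tilde u=f^0+u$. By \eqref{ueq}, $F$ solves \eqref{B} with data $F_0$ if $(u,\delta)$ is the pair \eqref{ud} generated by $g=g_0+g_1+g_2$, where
\be\label{g}
g_0=(L+\br\xi)f^0,\qquad g_1=Q(\tilde u,\tilde u),\qquad g_2=D\delta\,(\bF'_\delta-\bF')+2Q(\bF_\delta-\bF,\tilde u).
\ee
Note that $Ug_1=0$ and $\int Ug_2\,dx=0$. Since $H^2$ of a cube is an algebra, \eqref{bil} and Proposition \ref{smooth} give, box by box and for $[\delta]\le1$,
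\be\label{nl}
[g_0]'\lesssim[f^0],\qquad[g_1]'\lesssim[\tilde u]^2,\qquad[g_2]'\lesssim e^{-\eps_0|m_1|}[\delta]\big([\nabla_{t,y}\delta]+[\tilde u]\big).
\ee
The corresponding bounds hold for differences.

For $d=1$ define
\begin{align*}
\|(u,\delta)\|_\cX&=\sup_n\Big(\sum_m[u]_{n,m}+[\delta]_n+\br n^{1/2}\big(\sup_m[u]_{n,m}+[\dot\delta]_n\big)\Big),\\
\mathcal G&=\sup_n\Big(\sum_m\big(\br n^2[g_0]'+\br n^{1/2}[g_1]'\big)+\sup_m\big(\br n[g_1]'+\br n^{1/2}e^{2\eps|m|}[g_2]'\big)\Big).
\end{align*}
For $d=3$ define, omitting the index $m_1$ in the norms of $\delta$,
\begin{align*}
\|(u,\delta)\|_\cX&=\|[u]\|_{\ell^4}+\|e^{-\eps|m_1|}[u]\|_{\ell^2}+\|[\delta]\|_{\ell^6}+\|[\nabla_{t,y}\delta]\|_{\ell^2},\\
\mathcal G&=\|[g_0]'\|_{\ell^1}+\|[g_1]'\|_{\ell^2}+\|e^{\eps|m_1|}[g_2]'\|_{\ell^2}.
\end{align*}
We claim that, for arbitrary sources with $Ug_1=0$ and $\int Ug_2\,dx=0$,
\be\label{lin}
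\|(u,\delta)\|_\cX\lesssim\mathcal G .
\ee
By \eqref{ueq} and Lemma \ref{damp}, it suffices to prove this with $|u|$ in place of $[u]$, since convolution with $e^{-\eps_1|\cdot|}$ preserves the norms involved. We normalize $\mathcal G=1$.

\smallskip
2. ({\it Proof of \eqref{lin} for $d=1$}). Decompose $g_0$ and $g_1$ into boxes and $g_2$ into time intervals, and apply Proposition \ref{green} and \eqref{sum}. The source $g_0$ contributes $O(1)$ to $\sum_m|u|_{n,m}$ and to $\int_0^\infty|\dot\delta|$. It contributes
$$
\sum_{n'\le n}\br{n-n'}^{-1/2}\br{n'}^{-2}\lesssim\br n^{-1/2}
$$
to $\sup_m|u|_{n,m}+[\dot\delta]_n$. The sources $g_1,g_2$ contribute
$$
\sum_{n'\le n}\br{n-n'}^{-1/2}\br{n'}^{-1/2}\lesssim1
$$
to $\sum_m|u|_{n,m}+[\delta]_n$. Their contribution to $\sup_m|u|_{n,m}+[\dot\delta]_n$ is bounded by
$$
\sum_{n'\le n/2}\br n^{-1}\br{n'}^{-1/2}+\sum_{n/2<n'\le n}\br{n-n'}^{-1/2}\br n^{-1}+\br n^{-1/2}\sup_m\sum_N\br N^{-1}\Gamma(N,m,0).
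$$
The last two sums come from $g_1$ and $g_2$ respectively. All three terms are $O(\br n^{-1/2})$.

\smallskip
3. ({\it Proof of \eqref{lin} for $d=3$}). Let $\lambda=\gamma+i\omega$ with $0<\gamma\le1$, and put
$$
\cN(\zeta)=(1+\rho^{-1})\|\hat g_0\|'+\|\hat g_1\|'+\|\hat g_2\|'_\eps .
$$
We have $\sup_\zeta\|\hat g_0\|'\lesssim1$, and $(\omega^2+|\eta|^2)^{-1}$ is locally integrable on $\R^3$. So Plancherel's theorem gives $\iint\cN^2\,d\omega\,d\eta\lesssim1$, uniformly in $\gamma$.

For small $\rho$ apply Proposition \ref{low}, noting that $\hat u=h+(1-\hat\kappa)\rho^{-1}\beta\bF'$ and $1-\hat\kappa=O(\rho)$. For other $\rho$ apply Lemma \ref{fred}. Since $\hat\kappa$ decays rapidly, we obtain $\hat u=\hat u^\flat+\hat u^\sharp$ with
$$
\rho\br\rho^{10}|\hat\delta|+\|\hat u\|_{-\eps}+\rho\|\hat u^\flat\|+\|\partial_x\hat u^\flat\|+\|\hat u^\sharp\|\lesssim\cN .
$$
Thus $e^{-\gamma t}u$ is bounded in $L^2(\R^4;\V)+\dot H^1(\R^4;\V)$, and $e^{-\gamma t-\eps|x|}u$ is bounded in $L^2$. As $\dot H^1(\R^4)\subset L^4$, the box norms of $e^{-\gamma t}u$ are bounded in $\ell^4$. Likewise the derivatives of $e^{-\gamma t}\delta$ of orders $1$ to $10$ are bounded in $L^2(\R^3)$, and $\dot H^1(\R^3)\subset L^6$. Sobolev embedding on boxes and the limit $\gamma\to0$ give \eqref{lin}.

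\smallskip
4. ({\it Existence and decay}). By \eqref{f0} and \eqref{nl}, on the unit ball of the Banach space $\cX$ the sources \eqref{g} satisfy $\mathcal G\lesssim E_0+(E_0+\|(u,\delta)\|_\cX)^2$. Their Lipschitz constant is $O(E_0+\|(u,\delta)\|_\cX)$. By \eqref{lin}, the map taking $(u,\delta)$ to the pair generated by \eqref{g} is a contraction on a ball of radius $CE_0$. Its fixed point gives a global solution. We have $F-\bF\in\cY_T$ because $g\in L^2(0,T;H^2\V')$.

For $d=1$, the stated bounds follow from $H^2\subset L^\infty$ and interpolation between $\ell^1$ and $\ell^\infty$. For $d=3$, they follow from the $\ell^4$, $\ell^6$ and $\ell^2$ bounds, which also imply $\sup_m([\tilde u]_{n,m}+[\delta]_{n,m})\to0$ as $n\to\infty$.

\smallskip
5. ({\it Uniqueness and positivity}). Let $f=F-\bF$, and let $\bF+\tilde f$ be another solution. The difference $h=f-\tilde f$ satisfies $(\partial_t-\cL)h=Q(f+\tilde f,h)$. As long as $f$ and $\tilde f$ are small in $L^\infty(\bH)$, \eqref{bil} and \eqref{K} give
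$$
\frac d{dt}\|h\|_{L^2\bH}^2\lesssim\big(1+\|f\|^2_{L^\infty\V}+\|\tilde f\|^2_{L^\infty\V}\big)\|h\|^2_{L^2\bH} .
$$
The coefficient is locally integrable in time. Gronwall's lemma and continuity give $h=0$.

The function $h=\max(-F,0)\le|f|$ satisfies $(\partial_t+\xi\cdot\nabla+\nu_F)h\le2Q^+(\bF+|f|,h)$, with $\nu_F\ge\frac12\nu_0\br\xi$. So it obeys the same inequality, and vanishes.

\smallskip
6. ({\it Convergence of the shift for $d=1$}). Let $\mathcal C_\theta$ be the set of $(n,m)$ such that $\big||m|-an\big|\le\theta n$ for some $a\in\mathcal A$. Put
$$
Z=\sup_{\theta>0}\limsup_{n\to\infty}n^{1/2}\Big([\dot\delta]_n+\sup_{m:(n,m)\notin\mathcal C_\theta}[\tilde u]_{n,m}\Big)<\infty .
$$
Fix a small $\theta$ and take $(n,m)\notin\mathcal C_\theta$; this includes $m=0$. Let $0<\theta'\ll\theta$. We estimate the contributions to $n^{1/2}(|u|_{n,m}+[\dot\delta]_n)$ as $n\to\infty$.

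That of $g_0$ is $o(1)$ by dominated convergence, since $\Gamma(n-n',m,m')\to0$ for fixed $n',m'$.

By \eqref{nl}, $g_2$ and the part of $g_1$ outside $\mathcal C_{\theta'}$ obey the bounds defining $\mathcal G$ with constant $CE_0Z+o(1)$ as $n'\to\infty$. Any bounded set of times $n'$ contributes $o(1)$. By step 2, these sources contribute $CE_0Z+o(1)$.

For $(n',m')\in\mathcal C_{\theta'}$ with $n'\le n$, each number $n-n'-\tau$ is within $O(\theta'n)$ of one of boundedly many affine functions of $n'$. Each such function either has one of finitely many nonzero slopes, or is a constant $n\pm m/a$, of modulus $\gtrsim\theta n$. Hence $\Gamma\lesssim1/(\theta'^2n)$, except when $n'$ lies in a set $\mathcal I$ of $O(\theta'n)$ integers. The times outside $\mathcal I$ contribute $o(1)$. Those in $\mathcal I$ contribute at most
$$
C\sum_{n'\in\mathcal I}\br{n-n'}^{-1/2}\br{n'}^{-1/2}\lesssim\sqrt{\theta'} .
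$$

Let $\theta'\to0$, and use Lemma \ref{damp} to pass from $|u|$ to $[u]$ outside $\mathcal C_{2\theta}$. We get $Z\lesssim E_0Z$, so $Z=0$. The same splitting, applied to the last bound of Proposition \ref{green}, now shows that the part of $\delta$ generated by $g_1+g_2$ tends to zero.

The part generated by $g_0$ has integrable derivative, so it converges to the value of $\lim_{\lambda\downarrow0}\lambda\hat\delta$. For a source $g$ supported in one box, \eqref{Rloc} and \eqref{Rfar} show that this limit is the coefficient $\beta$ of $\cM(0)^{-1}W\hat g(0)$. By \eqref{mom}, $\int UW\hat g(0)\,dx$ equals $-\iint Ug\,dx\,dt$ plus a combination of outgoing $Jr_j(0)$. Sum over boxes, and use \eqref{mass} and $\iint Ug_0\,dx\,dt=\int Uf_0\,dx$. We find that
$$
\int Uf_0\,dx+\delta_\infty U(M_+-M_-)=\int U\big(F_0-\bF(\cdot-\delta_\infty)\big)\,dx
$$
lies in the outgoing span. By Lemma \ref{lop}, this determines $\delta_\infty$.
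\end{proof}

\section{Spectral vs.\ nonlinear instability}\label{s:conv}

\begin{proof}[Proof of Theorem \ref{conv}]
(i) Lemma \ref{fred} shows that the set is bounded, and closed in $\cZ\setminus\{0\}$. Under (D2), Proposition \ref{low} with $g_1=g_2=0$ excludes a neighborhood of the origin. For $d=1$ the set is discrete, by the analytic Fredholm theorem.

(ii) By Lemma \ref{fred}, $R(\lambda)$ is meromorphic in $\Re\lambda>0$, has poles of finite rank, and is bounded for large $|\lambda|$. Let $\gamma_0>0$ be the largest real part of a pole. Let $\mathcal V$ be the finite-dimensional sum of the generalized eigenspaces on $\Re\lambda=\gamma_0$, so that $\bF'\notin\mathcal V$. Nonnegative $C_c^\infty$ functions span a dense subspace of $L^2(\V')$. So we can choose one, $f_0$, such that $R(\lambda)f_0$ has a pole on that line.

The linearized solution with data $f_0$ is $f_L=f^0+\cS g_0$, as in \eqref{g}. Subtracting principal parts and applying the Paley--Wiener theorem gives, for some $j\geq0$,
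$$
f_L=G(t)\big(\pi(t)+o(1)\big)+r(t),\qquad G(t)=\br t^je^{\gamma_0t}.
$$
Here $\pi\ne0$ is a $\mathcal V$-valued trigonometric polynomial, the $o(1)$ term lies in $\mathcal V$, and $e^{-\gamma_1t}r\in L^2(\R_+;L^2\V)$ for some $\gamma_1<\gamma_0$. By Lemma \ref{damp}, $\|f_L\|_{\cY_t}\lesssim G(t)$.

With $\gamma=\frac32\gamma_0$, the same lemma and boundedness of $R$ on $\Re\lambda\geq\gamma$ give
$$
\|\cS g\|_{\cY_t}\lesssim e^{\gamma t}\|e^{-\gamma\cdot}g\|_{L^2(0,t;H^2\V')} .
$$
Hence $\cS Q$ is a bilinear map of norm $O(G(T))$ for the norm $\sup_{t\le T}\|f\|_{\cY_t}/G(t)$. Fix a small $\theta$, let $T$ be large, and take $F_0=\bF+\theta f_0/G(T)$. Then $F_0\geq0$, and $E_0\to0$ as $T\to\infty$. By contraction the solution $F=\bF+f$ exists on $[0,T]$, with
$$
\|f\|_{\cY_T}\lesssim\theta,\qquad\|f-\theta f_L/G(T)\|_{\cY_T}\lesssim\theta^2 .
$$

Choose $R$ so that restriction to $(-R,R)$ is injective on $\mathcal V\oplus\C\bF'$. Since $\int_{T-1}^T|\pi|^2$ is bounded below, there is $t\in[T-1,T]$ at which the distance from $f(t)$ to $\C\bF'$ in $L^2(-R,R;\bH)$ is $\gtrsim\theta$. Suppose that $\|F(t)-\bF(\cdot-s)\|_{L^\infty\bH}\le\theta^2$ for some $s$. Since $\|\bF(\cdot-s)-\bF\|_{L^\infty\bH}\gtrsim\min(|s|,1)$, we have $|s|\lesssim\theta$. Then $f(t)=-s\bF'+O(\theta^2)$, a contradiction for small $\theta$.
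\end{proof}

\section{Discussion and open problems}\label{s:disc}

The main question left open is whether strong profiles satisfy (D1)--(D2). By Theorem \ref{conv}(i), once (D2) is known, (D1) needs to be checked only on a compact set of frequencies, where the operators are Fredholm. This seems a natural target for validated numerics. Our constants are not uniform in the Mach number; for example, the quantity $5\mu^2-1$ in Lemma \ref{lop} vanishes in the strong-shock limit.

We have not obtained decay rates for $d=3$, nor treated $d=2$, where the Sobolev embeddings in step 3 of Section \ref{s:proof} are insufficient. The hard-sphere kernel is used through the bound $|\xi|\lesssim\nu$, which permits exponential weights in $x$. Softer potentials would need a different treatment of large velocities.

\appendix
\section{Collision and averaging estimates}\label{a:coll}

Let $\mathsf m=e^{-b|\xi|^2}$, so that $\mathsf m'\mathsf m_*'=\mathsf m\mathsf m_*$. By the Cauchy--Schwarz inequality and the pre-postcollisional change of variables,
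$$
\Big|\int\mathsf m^{-1/2}Q^+(\mathsf m^{1/2}f,\mathsf m^{1/2}g)\,h\,d\xi\Big|^2\le\iint|\xi-\xi_*||f|^2|g_*|^2\ \iint|\xi-\xi_*|\,\mathsf m_*|h|^2 .
$$
Together with $|\nu_g|\lesssim\br\xi|g|_\bH$, this gives \eqref{bil}.

The closure of $\{\bF(x)\}$ is compact in $\V$, and consists of nonnegative functions with nonzero mass flux. For each such $f$, $\inf_\xi\nu_f/\br\xi$ is positive, and it depends continuously on $f$. So $\nu\ge\nu_0\br\xi$.

We have $K(x)h=2Q^+(\bF,h)-\bF\nu_h$. Suppose that $|f|\lesssim\mathsf m$. By Grad's formulas \cite[Ch.~3]{Gl}, the operators $h\mapsto Q^+(f,h)$ and $h\mapsto f\nu_h$, conjugated by $\mathsf m^{1/2}$, have kernels $O(|\xi-\xi_*|^{-1}e^{-\theta|\xi-\xi_*|^2})$. Truncation to bounded $\xi,\xi_*$ makes them Hilbert--Schmidt, with an error that is small from $\V$ to $\V'$ by Schur's test. So they are compact, and by \eqref{bil} and density this holds for every $f\in\V$.

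The operators in \eqref{K} thus form a compact family of compact operators. They are uniformly small on the orthogonal complement in $\V$ of finitely many functions in $C_c^\infty(\{\xi_1\ne0\})$, which gives \eqref{K}.

Finally, \eqref{av} follows from the Cauchy--Schwarz inequality and
$$
\int_{\operatorname{supp}\phi_i}|1+D_\zeta+ik\xi_1|^{-2}d\xi\le C_{\phi_i}(1+\rho+|k|)^{-1}.
$$
This is clear if $|\lambda|\gg|(k,\eta)|$. Otherwise, integrate first in the direction of $(k,\eta)$.

\section{Two Fourier estimates}

\begin{lemma}\label{osc}
{\rm(i)} A Fourier multiplier in $t$, with values in operators between Hilbert spaces and with symbol bounded in $C^2(\R)$, has norm $O(\br N^{-2})$ from $L^2(0,1)$ to $L^2(N,N+1)$.

{\rm(ii)} Let $\vartheta_1,\vartheta_2$ be analytic and satisfy \eqref{vt}, and let $\mathsf b$ be analytic and bounded, for $|\lambda|<\rho_0$. Let $\phi\in C_c^\infty(-\rho_0,\rho_0)$. For $\tau_1,\tau_2\ge0$, $\tau=\tau_1+\tau_2$, $k\in\{0,1\}$ and $t\ge-1$,
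$$
\Big\|\int e^{i\omega t}\phi(\omega)\,\omega^k\,(\mathsf b\,e^{-\tau_1\vartheta_1-\tau_2\vartheta_2})(i\omega)\,d\omega\Big\|\lesssim\br t^{-\frac{1+k}2}\Big(1+\frac{(t-\tau)^2}{\br t}\Big)^{-1}.
$$
\end{lemma}

\begin{proof}
(i) The symbol multiplies $H^2$, so the operator is bounded on $L^2(\br t^4dt)$.

(ii) Factor out $e^{i\omega(t-\tau)}$. The $j$th derivative of the remaining amplitude is $O(\br\tau^{(j-k)/2}e^{-\theta\tau\omega^2})$. Integrating by parts zero or four times bounds the integral by
$$
C\br\tau^{-\frac{1+k}2}\big(1+(t-\tau)^2/\br\tau\big)^{-2}.
$$
This suffices if $\br t$ and $\br\tau$ are comparable. Otherwise $|t-\tau|$ is comparable to $T=\max(\br t,\br\tau)$. The last bound is then $O(T^{-2})$, while the claimed one is $\gtrsim T^{-2}$.
\end{proof}

\end{document}
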